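\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ends}{\operatorname{end}}

\begin{document}

\title{Insecurity for Finsler metrics and magnetic flows}
\author{Claude}
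\date{Autonomous unpublished manuscript}

\begin{abstract}
A manifold is secure if, for any two points, finitely many point obstacles intercept all geodesics from the first to the second. Bangert and Gutkin showed that a secure closed Riemannian surface of positive genus is flat.

We classify the secure closed Finsler manifolds of every dimension, reversible or not: the metric is the sum of a flat metric and an exact one-form. We also show that a magnetic flow on a closed Riemannian manifold is secure, at any given energy, only if the metric is flat and the field vanishes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge2$. Finsler metrics are smooth and strongly convex off the zero section, and need not be reversible. A Finsler metric is \emph{flat} if it is invariant under the parallel transport of a flat Riemannian metric, so that $M$ is a quotient of a Minkowski space.

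An ordered pair $(x,y)$ of points, possibly equal, is \emph{secure} if some finite subset of $M\setminus\{x,y\}$ meets every nonconstant geodesic from $x$ to $y$. The manifold is secure if all pairs are. Flat Riemannian manifolds are secure \cite{GS}. Burns and Gutkin \cite{BG}, and Lafont and Schmidt \cite{LS}, proposed the converse.

\begin{conj}\label{conj}
A secure closed Riemannian manifold is flat.
\end{conj}

Bangert and Gutkin \cite{BaG} proved that a Riemannian two-torus is secure exactly when it is flat. Our first result extends their theorem to all closed manifolds and all Finsler metrics. See Theorem~\ref{final}.

\begin{mainthm}\label{finsler}
A closed Finsler manifold $(M,F)$ is secure if and only if $F=F_0+du$, where $F_0$ is a flat Finsler metric and $u\in C^\infty(M)$. A reversible Finsler metric on $M$ is secure if and only if it is flat.
\end{mainthm}

Now let $M$ be Riemannian and let $\sigma$ be a closed two-form. The \emph{magnetic geodesics} are the unit speed solutions of $\langle\nabla_{\dot c}\dot c,\cdot\,\rangle=\sigma(\,\cdot\,,\dot c)$. Other energies correspond to rescaling $\sigma$. Security is defined as before. The next theorem includes non-exact fields and low energies, where these curves are in general not the geodesics of a Finsler metric on $M$.

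\begin{mainthm}\label{magnetic}
The magnetic geodesics on a closed Riemannian manifold are secure if and only if the metric is flat and $\sigma=0$.
\end{mainthm}

Each theorem contains Conjecture~\ref{conj} as a special case. The proof uses less than the security of all pairs, and also gives the following.

\begin{maincor}\label{cor}
Let $(M,F)$ have no conjugate points. Unless $F$ is a flat metric plus an exact form, the insecure pairs form a nonmeagre subset of $M\times M$.
\end{maincor}

We turn to earlier work, all of it Riemannian. Conjecture~\ref{conj} was proved for locally symmetric spaces in \cite{GS}, for nonpositive curvature in \cite{BG,LS}, and for surfaces of positive genus in \cite{BaG}; see also \cite{Ho}. For metrics without conjugate points, it was proved in \cite{BG} assuming a uniform bound on the number of obstacles. Generic metrics are insecure \cite{GK}, and some analytic two-spheres have no secure pair \cite{GL}.

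The argument of \cite{BaG} for tori starts from Hopf's theorem that a nonflat torus has conjugate points. This fails badly for Finsler tori \cite{Ch}. Our proof relies instead on recurrence and on the symplectic geometry of Jacobi fields. It borrows the halving argument of \cite{BG,LS} in Lemma~\ref{finite}. Section~\ref{leaves} is modelled on the construction of flats from parallel Jacobi fields \cite{BBE}. The very last step, from straight geodesics to the form of $F$, is a theorem of \'Alvarez Paiva and Barbosa Gomes \cite{AB}.

\section{Geodesics, Jacobi fields, and focusing}

We prove both theorems at once. From now on $F$ is a Finsler metric, $\sigma$ is a closed two-form, and \emph{either $\sigma=0$ or $F$ is Riemannian}. Near any point, $\sigma=d\beta$ with $\beta$ so small that $F+\beta$ is a Finsler metric. A \emph{geodesic} is a curve that is locally a geodesic of $F+\beta$, parameterized by $F$-arclength.

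The geodesics define a flow $\phi_t$, with generator $G$, on the unit bundle $\pi:SM\to M$ of $F$. We write $c_v(t)=\pi\phi_tv$. This is a Hamiltonian flow on a compact energy level. Hence the vectors that are recurrent in both time directions are dense.

The fibre Hessian of $F$ is an inner product on $N_v=T_{\pi v}M/\R v$. A vector $\xi\in T_vSM$ defines the \emph{Jacobi field} $J(t)=\pi_*d\phi_t\xi\in N_{\phi_tv}$. This identifies $\cJ_v=T_vSM/\R G$ with the solution space of an equation
\[
J''+RJ=0 .
\]
Here $R$ is symmetric and the prime is a metric covariant derivative along $c_v$; both depend smoothly on $v$. For $\sigma=0$ see \cite{BCS}. The form $\sigma$ adds to the second variation the term $\sigma(J,J')$ and terms of order zero, and the former is absorbed by adding a skew operator to the derivative. A vertical vector $\xi$, viewed in $T_{\pi v}M$, gives $J(0)=0$ and $J'(0)=\xi$ mod $v$.

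The Wronskian $\omega(J_1,J_2)=\langle J_1',J_2\rangle-\langle J_1,J_2'\rangle$ is a flow invariant symplectic form, and $V_t=\{J:J(t)=0\}$ is Lagrangian. Times $a,b$ are \emph{conjugate} if $V_a\cap V_b\ne0$. We use two standard facts. An isotropic subspace meets $V_t$ nontrivially only for a discrete set of $t$. The determinant of $J\mapsto J(b)$ on $V_a$ has only zeros of finite order in $b$.

If $t$ and $Z_1,Z_2\in V_t$ depend on a parameter $s$, then differentiating $Z_2(t)=0$ gives
\begin{equation}\label{cross}
\omega(Z_1,\partial_sZ_2)=-(\partial_st)\,\langle Z_1'(t),Z_2'(t)\rangle .
\end{equation}

A \emph{segment} is an element $(v,\ell)$ of $SM\times(0,\infty)$, identified with $c_v|_{[0,\ell]}$. Its \emph{pair} is $(v,\phi_\ell v)$, and its \emph{ends} are $\ends(v,\ell)=(c_v(0),c_v(\ell))$. The map $\ends$ is a local diffeomorphism exactly at the nonconjugate segments, which form an open dense set. By Sard's theorem, it takes meagre sets to meagre sets.

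\begin{lem}\label{finite}
If $M$ is secure, then:
\begin{itemize}
\item[(C1)] the secure pairs form a residual subset of $M\times M$;
\item[(C2)] for all $x,y,L$, only finitely many segments of length at most $L$ go from $x$ to $y$.
\end{itemize}
\end{lem}

\begin{proof}
Only (C2) needs proof. Suppose it fails for $x,y,L$. Infinitely many of these segments pass through one blocking point $z$. It cuts each of them into two pieces, one of length at most $L/2$. A given piece arises from only finitely many of the segments. So (C2) fails for $x,z,L/2$ or for $z,y,L/2$. Iterating, we contradict the fact that a short segment is determined by its ends.
\end{proof}

From Section~\ref{screens} until Theorem~\ref{final}, we assume (C1) and (C2).

\section{Outline of the proof that secure manifolds are flat}

By a category argument, the obstacles for long segments can be chosen locally as finitely many smooth functions $z(x,y)$ of the ends. By recurrence, the pair of any segment, however short, is a limit of pairs of long blocked segments. To pass to this limit we use the tangent space of the orbit relation of the flow. It singles out a space $D$ of Jacobi fields, which contains the directions in which orbits return to themselves.

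One obstacle on a long segment gives a differential identity for $D$, and two obstacles give another. For very short segments these identities force $D$ to consist of parallel fields, up to a scalar factor. This is the Key Lemma.

It follows that a generic geodesic lies in a leaf of dimension $1+\dim D$, which is totally geodesic in an open cone of directions. Within the leaf, an almost closed geodesic can be closed up without moving its initial point. If the leaves had positive codimension, we would get a continuum of loops, against (C2). So $\dim D=n-1$, and then the maps $z$ straighten the geodesics.

\begin{exa}
On a flat torus the obstacles can be taken to be the branches of the midpoint map, and $D$ consists of all parallel normal fields. The product of a round two-sphere and a circle also satisfies (C1). There the leaves are the products of great circles with the circle, $\dim D=1<n-1$, and (C2) fails.
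\end{exa}

\section{Smooth families of blocking points}\label{screens}

\begin{defin}
Let $P\subset M\times M$ be open. A smooth map $z:P\to M$ \emph{follows} a nonconjugate segment if, near that segment, there is a smooth function $t(v,\ell)\in(0,\ell)$ with $c_v(t(v,\ell))=z(\ends(v,\ell))$.

A \emph{screen} on $P$ consists of smooth maps $z_1,z_2:P\to M$ such that, with $z_0(x,y)=x$ and $z_3(x,y)=y$, all maps $(z_i,z_j)$, $i<j$, are local diffeomorphisms. It \emph{catches} a segment if both $z_1$ and $z_2$ follow it.
\end{defin}

\begin{prop}\label{baire}
Every nonempty open subset of $M\times M$ contains a nonempty open set $P$ with the following property. There are a number $L$ and finitely many screens on $P$ that together catch a dense subset of the segments with ends in $P$ and length greater than $L$.
\end{prop}

\begin{proof}
``Generic'' means outside a meagre set. We start with four observations.

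(i) \emph{For generic $(x,y)$, the segments from $x$ to $y$ are nonconjugate and lie on distinct orbits.} The vectors $v$ with $c_v(t)=c_v(0)$ for some $1/k\le|t|\le k$ form a closed set. By (C2) it is finite in each fibre, so it is nowhere dense. Discard the ends of all segments that are conjugate, or whose initial or terminal vector lies in one of these sets. A complete geodesic extending a remaining segment visits $x$ once and $y$ once.

(ii) \emph{Given a smooth map $z$, for generic $(x,y)$ it follows every segment from $x$ to $y$ that has $z(x,y)$ as an interior point.} Consider the equation $c_v(t)=z(\ends(v,\ell))$ in a chart near a solution. One of its components determines a smooth function $t=t(v,\ell)$. The full equation then defines a relatively closed set of segments, and we discard the ends of its boundary points. Countably many such neighbourhoods cover all solutions.

(iii) \emph{Given $z$, for generic $(x,y)$ the following holds: if $z$ follows three segments from $x$ to $y$, then $\partial_xz$ and $\partial_yz$ are invertible at $(x,y)$.} We may assume that both ranks are locally constant. A nonzero vector in $\ker\partial_yz$ is then the initial velocity of a curve $y(s)$ on which $z(x,\cdot)$ is constant. Continue one of the three segments to segments from $x$ to $y(s)$. They all pass through $z(x,y)$, so by (C2) their initial vector is constant. Hence $\dot y(0)$ is proportional to the terminal vector of the segment. But the three terminal vectors are distinct by (i), and a line contains only two unit vectors. The argument for $\partial_xz$ is symmetric.

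(iv) \emph{There is a countable family $\cF$ of smooth maps such that, whenever two nonconjugate segments from $x$ to $y$ cross with independent velocities, the crossing point is $z(x,y)$ for some $z\in\cF$.} Project a neighbourhood of the crossing to a plane so that the two curves become transverse. For nearby ends, let $z$ be the point of the first segment over the planar crossing. Again countably many neighbourhoods suffice.

Let $(x,y)$ be generic, hence secure. By (i) and (iv), a blocking point lying on three segments has the form $z(x,y)$ with $z\in\cF$. Restrict each $z\in\cF$ to the open set where both partial derivatives are invertible. By (ii) and (iii), finitely many members of $\cF$ follow all but finitely many segments from $x$ to $y$.

The maps $(x,y)\mapsto(x,z(x,y))$, $z\in\cF$, are local diffeomorphisms. So for generic $(x,y)$ the same conclusion holds for every pair $(x,z(x,y))$. Distinct segments from $x$ to $y$ have distinct initial pieces. Thus all but finitely many of them are followed by both maps in one of finitely many couples
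\[
z_2=z,\qquad z_1(x,y)=\tilde z(x,z(x,y)),\qquad z,\tilde z\in\cF .
\]
Here $(z_1,z_2)$ is a local diffeomorphism. Drop the couples for which $z_1$ follows at most two segments from $x$ to $y$. By (iii), applied to the countably many maps $z_1$, the others are screens near $(x,y)$.

We obtain a countable family of screens by restricting each couple to the largest open set where it is one. For a finite subfamily and an integer $L$, consider the pairs $(x,y)$ in the common domain such that the subfamily catches all segments from $x$ to $y$ longer than $L$. These countably many sets cover a residual set. By Baire's theorem, one of them is dense in an open subset $P$ of the given open set and of the common domain. Since $\ends$ is open on a dense open set, $P$ has the required property.
\end{proof}

We call such sets $P$, with their screens, \emph{good}. Let $c|_{[a,b]}$ be caught by a screen, let $z$ be $z_1$ or $z_2$, and put $A=\partial_xz$, $B=\partial_yz$. For nearby end times we have $z(c(a),c(b))=c(t(a,b))$. Differentiating the definition of ``follows'' gives
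\begin{equation}\label{AB}
A\dot c(a)=t_a\dot c(t),\quad B\dot c(b)=t_b\dot c(t),\quad J(t)=AJ(a)+BJ(b)
\end{equation}
for every Jacobi field $J$. The partial derivatives $t_a,t_b$ are nonzero, since $A$ and $B$ are invertible.

Write $t_0=a,t_1,t_2,t_3=b$ for the four times. By \eqref{AB}, the differential of $(z_i,z_j)$ induces an isomorphism $(J(a),J(b))\mapsto(J(t_i),J(t_j))$. Hence
\begin{equation}\label{nonconj}
a,\ t_1,\ t_2,\ b\ \text{ are pairwise nonconjugate.}
\end{equation}

\section{The tangent space of the orbit relation}

Let $\cR=\{(v,\phi_tv):v\in SM,\ t\in\R\}$, with the topology induced from $SM\times SM$. A smooth function on an open subset of $SM\times SM$ is \emph{null} if it vanishes at the points of $\cR$ in its domain. For $q\in\cR$, let $\cT_q$ be the common kernel of the differentials at $q$ of all null functions. This is the smooth version of the Zariski tangent space.

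A vector field has values in the spaces $\cT_q$ along $\cR$ if and only if it takes null functions to null functions. Such fields are therefore closed under brackets. Put
\[
\cD_v=\{\xi:(0,\xi)\in\cT_{(v,v)}\},\qquad D_v=\cD_v/\R G\subset\cJ_v,\qquad d=\dim D_v .
\]
The set $\cR$ contains the diagonal and is invariant under the flow in each factor. So $\cD$ contains $G$, is flow invariant, and
\begin{equation}\label{tangent}
\cT_{(v,\phi_tv)}=\{(\xi,\xi'):\xi'-d\phi_t\xi\in\cD_{\phi_tv}\}.
\end{equation}
For $q=(v,w)$, let $\cL_q$ be the image of $\cT_q$ in $\cJ_v\times\cJ_w$. The function $d$ is upper semicontinuous. Hence the set $O\subset SM$ where it is locally constant is open, dense and invariant.

\begin{lem}\label{manifold}
Near any $q\in\cR\cap(O\times O)$, the set $\cR$ lies in a submanifold $\cN$ such that $T_{q'}\cN=\cT_{q'}$ for all nearby $q'\in\cR$. The distribution $\cD$ is smooth and involutive on $O$.
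\end{lem}

\begin{proof}
Define $\cN$ by a maximal set of null functions with independent differentials at $q$. Then $\cT_{q'}\subset T_{q'}\cN$, and the dimensions agree by \eqref{tangent}. Taking $q$ on the diagonal shows that $\cD$ is smooth. For sections $Y$ of $\cD$, the fields $(0,Y)$ have values in $\cT$ along $\cR$. Hence so do their brackets.
\end{proof}

Fix a good set $P$. The \emph{type} of a caught segment consists of its screen and the signs of $\partial_at_1$ and $\partial_at_2$. There are finitely many types $k$. Let $C_k\subset\cR$ be the set of pairs of segments of type $k$, and let $\cR_k$ be the interior of its closure, both taken in $\cR$. A segment $(v,\ell)$ of type $k$ is \emph{regular} if $v\in O$ and its pair lies in $\cR_k$. Regular segments form an open set.

\begin{lem}\label{dense}
The closures of the sets $\cR_k$ cover the part of $\cR$ over $P$. As $P$ varies, the pairs of regular segments are dense in $\cR$.
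\end{lem}

\begin{proof}
Recurrent vectors are dense. So every point of $\cR$ is a limit of pairs of arbitrarily long segments, and we may take these to have ends in good sets. By Proposition~\ref{baire}, the closures of the $C_k$ cover the part of $\cR$ over $P$. The interiors of the members of a finite closed cover have dense union. Finally, $C_k\cap\cR_k$ is dense in $\cR_k$, and $\cR\cap(O\times O)$ is open and dense in $\cR$.
\end{proof}

Fix a type $k$, and let $z$ be $z_1$ or $z_2$. For $(v,w)$ over $P$, put
\[
\Psi(v,w)=Av\wedge Bw .
\]
Let $m(v,w)\in SM$ be the unit vector in the direction of $\pm Av$, with the sign prescribed by the type. At the pair of a segment of type $k$, equation \eqref{AB} gives $\Psi=0$ and $m=\dot c(t)$.

Let $q$ be the pair of a regular segment of type $k$. Then $C_k$ is dense in $\cR$ near $q$. So $\Psi$ is null near $q$, and the map $(v,w)\mapsto(v,m(v,w))$ pulls null functions back to null functions. By \eqref{tangent},
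\begin{equation}\label{dm}
d_qm(0,\cD)\subset\cD .
\end{equation}

\begin{lem}\label{Lambda}
Let $c|_{[a,b]}$ be regular. Then $D\cap V_a=D\cap V_b=0$. There is a linear map $\Lambda:D\to D$, unchanged under small changes of $a$ and $b$, such that $BY(b)=(\Lambda Y)(t)$ for $Y\in D$.
\end{lem}

\begin{proof}
An element of $D\cap V_b$ is represented by a vertical vector $\xi\in\cD_w$. Then $0=d\Psi(0,\xi)=Av\wedge B\xi$. So $\xi$ is proportional to $w$ and tangent to the unit sphere at $w$, that is, $\xi=0$. The same argument applies at $a$.

Let $\Lambda$ be induced by $\xi\mapsto dm(0,\xi)$. It maps $D$ to $D$ by \eqref{dm}, and $BY(b)=(\Lambda Y)(t)$ because $m$ lies over $z$. Let $\psi$ be a local submersion near $m(q)$ whose fibres are flow lines. The derivatives of $\psi\circ m$ along $(G,0)$ and $(0,G)$ vanish on $C_k$, so they are null near $q$. Since $\cR$ is invariant under both flows, the function $\psi\circ m\circ(\phi_s\times\phi_{s'})-\psi\circ m$ is null near $q$ for small $s,s'$. Its differential therefore kills $(0,\cD)$, which says that $\Lambda$ is unchanged.
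\end{proof}

For a segment $(v,\ell)$ with $v\in O$, let $\cP$ be the manifold of pairs $(v',w')$ near $(v,\phi_\ell v)$ such that $\phi_\ell v'$ and $w'$ lie in one plaque of $\cD$. The fields $(0,Y)$, with $Y$ a section of $\cD$, span the fibres of the first projection of $\cP$. The pairs $(v',\phi_\ell v')$ form a section. This gives the following principle.
\begin{itemize}
\item[$(*)$] Suppose that a function and all its iterated derivatives along the fields $(0,Y)$ vanish at the pairs of all segments near $(v,\ell)$. Then its restriction to $\cP$ vanishes to infinite order at those pairs.
\end{itemize}

\begin{lem}\label{jets}
Let $P$ be good. For an open dense set of segments with ends in $P$, there is a screen on $P$ such that $\Psi|_{\cP}$ vanishes to infinite order at the pair of the segment. For a regular segment, this holds with the screen of its type.
\end{lem}

\begin{proof}
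Work in $O\times O$. The function $\Psi$ is null near each point of $\cR_k$. So it vanishes on the closure of $\cR_k$, together with its iterated derivatives along the fields $(0,Y)$. By Lemma~\ref{dense}, the preimages of these closures form a finite closed cover of the segments with ends in $P$. Apply $(*)$ in their interiors.
\end{proof}

\section{The key lemma}

In this section and the next we work in the part of $O$ where $d\ge1$.

\begin{lem}[Key Lemma]\label{key}
For $v\in O$ there are a smooth function $f$ and a $d$-dimensional space $H$ of parallel normal fields along $c_v$ such that $D_v=\{fe:e\in H\}$.
\end{lem}

We need some notation and three lemmas. For nonconjugate $a,b$, define $K=K(a,b):D\to V_a$ by the condition $KY-Y\in V_b$. Put
\[
Q_0(Y)=|(KY)'(a)|^2,\qquad Q_1(Y)=|(KY-Y)'(b)|^2 .
\]
We use the same letters for the associated bilinear forms. Call $a<b$ \emph{admissible} if they are nonconjugate and $D\cap V_a=D\cap V_b=0$. Both forms are then positive definite. We define an operator $T$ on $D$ by $Q_0(\cdot,\cdot)=Q_1(T\cdot,\cdot)$.

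\begin{lem}\label{T}
On a regular segment, let $\Lambda_1,\Lambda_2$ correspond to $z_1,z_2$. Then $\Lambda_i$, $1-\Lambda_i$ and $\Lambda_1-\Lambda_2$ are invertible. For each of the two maps $z$,
\begin{equation}\label{Teq}
(K-\Lambda)D\subset V_t,\qquad T=\frac{t_a}{t_b}\,\Lambda(1-\Lambda)^{-1}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{AB}, $(KY)(t)=BY(b)=(\Lambda Y)(t)$, which is the inclusion. Put $\Lambda_0=0$ and $\Lambda_3=1$, so that $KY-\Lambda_iY\in V_{t_i}$ for all four indices. If $\Lambda_iY=\Lambda_jY$ with $i\ne j$, then \eqref{nonconj} gives $KY=\Lambda_iY\in V_a\cap D=0$. So $Y(b)=0$, and $Y=0$.

For $Y_1,Y_2\in D$, write
\[
Z_i=(K-\Lambda)Y_i=K(1-\Lambda)Y_i+(K-1)\Lambda Y_i .
\]
The two summands lie in $V_a$ and $V_b$. Since $\Lambda$ is constant, $\partial_aZ_2=\partial_aKY_2\in V_b$ and $\partial_bZ_2=\partial_b(K-1)Y_2\in V_a$. Apply \eqref{cross} at $t$, and also at $a$ or $b$:
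\begin{align*}
t_a\langle Z_1'(t),Z_2'(t)\rangle&=-\omega(Z_1,\partial_aZ_2)=Q_0((1-\Lambda)Y_1,Y_2),\\
t_b\langle Z_1'(t),Z_2'(t)\rangle&=-\omega(Z_1,\partial_bZ_2)=Q_1(\Lambda Y_1,Y_2).
\end{align*}
This gives the formula for $T$.
\end{proof}

\begin{lem}\label{approx}
Let $a,b$ be admissible along $c$. Take regular segments whose pairs $q'$ converge to $q=(\dot c(a),\dot c(b))$. Then their spaces
\[
\Pi=\{(KY,KY-Y):Y\in D\}\subset\cL_{q'},
\]
and the forms $Q_0,Q_1$ on $\Pi$, converge to those of $c$. So do all derivatives with respect to the two end times.
\end{lem}

\begin{proof}
By \eqref{tangent}, $\Pi$ is the intersection of $\cL_q$ with $V_a\times V_b$. It is transverse, because $a,b$ are nonconjugate. By Lemma~\ref{manifold}, $\cL_{q'}\to\cL_q$. The curves of subspaces $V$ near the two ends, and the forms $|J'|^2$ on them, depend smoothly on the two end vectors.
\end{proof}

\begin{lem}\label{scalar}
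Along every geodesic in $O$, the space $D$ is isotropic, and $T$ is scalar for all admissible $a,b$. For nonzero $Y_1,Y_2\in D$, the ratio $|Y_1|/|Y_2|$ is constant. On regular segments $\Lambda_1,\Lambda_2$ are scalar.
\end{lem}

\begin{proof}
Put $\chi=(\operatorname{tr}T)^d/\det T$. The operator $T$ is diagonalizable with positive eigenvalues, so it is scalar exactly when $\chi=d^d$. By \eqref{Teq}, $\partial_a\chi=\partial_b\chi=0$ on regular segments. By Lemmas~\ref{dense} and~\ref{approx}, this holds for all admissible $a,b$.

First consider a geodesic on which $D\cap V_a=0$ for some $a$. As $h=b-a\to0$,
\[
h^2Q_0(Y)=|Y(b)|^2+O(h^2),\qquad h^2Q_1(Y)=|Y(a)|^2+O(h^2).
\]
So $T\to1$, and $T$ is scalar for small $h$. The terms of first order in $h$ then show that $|Y_1|/|Y_2|$ has zero derivative at $a$.

These ratios are thus constant on each component of $\{t:D\cap V_t=0\}$. At a finite endpoint $s$ of a component, one nonzero $Y\in D$ vanishes, so all do. The map $Y\mapsto Y(t)/(t-s)$ is then injective near $s$, so another component is adjacent at $s$, with the same ratios. Zeros of a Jacobi field are discrete, so the ratios are constant on $\R$.

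Keep $a$ fixed. The times $b>a$ that are not admissible form a discrete set; let $s$ be one of them. Let $\delta(b)$ be the determinant of $J\mapsto J(b)$ on $V_a$. The forms $\delta^2Q_i$ are smooth at $s$. Near $s$,
\[
|Y(b)|^2\le CQ_0(Y),\qquad |Y(a)|^2\le CQ_1(Y),
\]
so $\det(\delta^2Q_i)$ vanishes at $s$ to at most finite order. Hence $\chi$ is a quotient of smooth functions whose denominator has a nonzero Taylor series at $s$. Its constant values on the two sides of $s$ must then agree. So $T$ is scalar for all admissible $a,b$.

This applies to regular segments, by Lemma~\ref{Lambda}. There \eqref{Teq} shows that $\Lambda$ is a scalar $\lambda\ne0,1$. The polynomial $\omega(KY_1-\mu Y_1,KY_2-\mu Y_2)$ in $\mu$ has degree at most two and the roots $0,1,\lambda$. Hence $\omega(Y_1,Y_2)=0$. By density, $D$ is isotropic throughout $O$. Therefore every geodesic in $O$ has times with $D\cap V_a=0$, and the preceding argument applies to it.
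\end{proof}

\begin{proof}[Proof of Lemma~\ref{key}]
Write $D(t)=\{Y(t):Y\in D\}$. Let $a$ and $b$ vary in a small interval on which $D\cap V_t=0$. For $J\in V_a$ we have $J(b)=(b-a)S(a,b)J'(a)$ in a parallel frame, where $S=1+O((b-a)^2)$ is smooth. Fix a nonzero $\eta\in D^*$. There is a unique $J=J[a,b]\in V_a$ with
\[
S(a,b)J'(a)\in D(b),\qquad \omega(J,Y)=\langle J'(a),Y(a)\rangle=\eta(Y)\quad(Y\in D).
\]
It is smooth in $(a,b)$, including on the diagonal. For $a\ne b$ we have $J=KY$ with $Y=Y[a,b]\in D$, and $J-Y=J[b,a]$ by isotropy. Thus
\begin{equation}\label{symm}
J[a,b]-J[b,a]\in D .
\end{equation}
Also $T=|J[a,b]'(a)|^2/|J[b,a]'(b)|^2$ extends smoothly to the diagonal, with value $1$. The derivatives $J_a,J_b,\dots$ with respect to the parameters are $\omega$-orthogonal to $D$. In their mutual $\omega$-products we may therefore compute modulo $D$.

For $\kappa\in\R$, put $X=\partial_a-\kappa T\partial_b$. We claim that
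\begin{equation}\label{cubic}
\omega(XJ,XXJ)=0 .
\end{equation}
It suffices to treat $a<b$. The map $(J_0,J_1)\mapsto\omega(J_0,\cdot)$ from $\Pi$ to $D^*$ is an isomorphism, and it remains one for the approximating segments of Lemma~\ref{approx}. So $J$ is defined for them too, using covectors that converge to $\eta$. By that lemma, it is enough to prove \eqref{cubic} for these regular segments.

The left side is a polynomial in $\kappa$ of degree at most three. Its cubic coefficient vanishes, since $J_b,J_{bb}\in V_a$. Let $\lambda$ be $\Lambda_1$, $\Lambda_2$ or $1$, and let $t$ be $t_1$, $t_2$ or $b$ accordingly. Then $Z=J-\lambda Y\in V_t$. For $\kappa=(1-\lambda)/\lambda$ we have $Xt=0$, by \eqref{Teq}. Hence $XZ$ and $XXZ$ lie in the Lagrangian space $V_t$, and \eqref{cubic} holds for this $\kappa$. These three values of $\kappa$ are distinct by Lemma~\ref{T}. The claim follows.

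Now take $\kappa=-1$ and $b=a$. By \eqref{symm}, $J_a\equiv J_b$ and $J_{aa}\equiv J_{bb}$ modulo $D$. As $J_b,J_{bb}\in V_a$, equations \eqref{cubic} and \eqref{cross} give
\[
0=4\,\omega(J_b,J_{ab})=-4\,|(J_b)'(a)|^2 .
\]
For fixed $a$, write $J'(a)=S(a,b)^{-1}Y^b(b)$ with $Y^b\in D$ smooth in $b$. We have shown that the derivative of this expression at $b=a$ vanishes. Hence $(Y^a)'(a)\in D(a)$. As $\eta$ varies, $Y^a$ runs through $D\setminus\{0\}$.

So $Y(a)\mapsto Y'(a)$ is an endomorphism of $D(a)$. It is symmetric by isotropy. Its Rayleigh quotient $(\log|Y|)'(a)$ does not depend on $Y$, by Lemma~\ref{scalar}. Hence it is scalar.

Each nonzero $Y\in D$ therefore spans a parallel line between consecutive zeros. The line is the same on both sides of a zero, since zeros are simple. Write one such field as $fe_0$ with $e_0$ parallel. For any $Y\in D$, the field $Y/f$ is smooth, and it is parallel off the zeros. So it is parallel everywhere.
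\end{proof}

\section{Totally geodesic leaves}\label{leaves}

The subspace $H_v\subset N_v$ is spanned by the vectors $Y(0),Y'(0)$ with $Y\in D_v$, so it depends smoothly on $v\in O$. By the Jacobi equation, $R$ acts on $H$ as a scalar. Hence the Jacobi fields with values in $H$ form a space $E_v\supset D_v$ of dimension $2d$.

Let $\cE_v\subset T_vSM$ be the preimage of $E_v$. This is a smooth invariant distribution. Let $\cV_v$ be its vertical part, which has dimension $d$. Put $\Theta_v=\pi_*\cE_v$; this space has dimension $d+1$ and contains $v$.

Let $\cZ\subset O$ be the set where $f(0)=0$. Near $\cZ$ we have $Y(0)=\zeta Y'(0)$ for $Y\in D$, where $\zeta=f(0)/f'(0)$ is a smooth function of $v$. On $\cZ$ we have $G\zeta=1$. So $\cZ$ is empty or a hypersurface transverse to the flow. Off $\cZ$, we have $\cE=\cD\oplus\cV$ and $\pi_*:\cD_v\to\Theta_v$ is an isomorphism.

\begin{lem}\label{integrable}
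The distribution $\cE$ is involutive. Each small plaque is an open subset of the unit bundle $S\Sigma$ of a $(d+1)$-dimensional submanifold $\Sigma\subset M$.
\end{lem}

\begin{proof}
We first show that $[\cD,\cE]\subset\cE$. Let $Y$ and $U$ be sections of $\cD$ and $\cE$, and let $\alpha$ be a one-form annihilating $\cE$. Near a diagonal point, $\cN$ submerses onto the first factor. So we can choose a field $(U(v),U'(v,w))$ tangent to $\cN$. By \eqref{tangent}, $U'\in\cE$ along $\cR$, and $U'\equiv U$ modulo $\cD$ on the diagonal.

Thus $\alpha(U')$ is null, and so is its derivative along $(0,Y)$. The bracket of $(0,Y)$ with $(U,U')$ is $(0,[Y,U'(v,\cdot)])$. It lies in $\cT$ along $\cR$, so $[Y,U']\in\cD$ there. Hence $d\alpha(Y,U')=0$ along $\cR$. Since $\cD$ is involutive, $d\alpha(Y,U)=0$, as asserted.

Now work off $\cZ$, and let $U$ be a section of $\cV$. Then $\pi_*[U,Y]$ is the derivative along $U$ of the $T_xM$-valued function $\pi_*Y$, and it lies in $\Theta$. So the subspace $\Theta\subset T_xM$ is constant along $U$. Sections of $\cV$ are exactly the vertical fields with values in $\Theta$. It follows that $[\cV,\cV]\subset\cV$.

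Hence $\cE$ is involutive off $\cZ$, and everywhere by continuity. A small plaque projects with constant rank onto a submanifold $\Sigma$ with tangent spaces $\Theta_v\ni v$. So the plaque lies in $S\Sigma$, and both have dimension $2d+1$.
\end{proof}

In a small plaque of $\cE$ disjoint from $\cZ$, the plaques of $\cD$ are graphs over $\Sigma$. They define local diffeomorphisms $h_{xy}$ from $S_x\Sigma$ to $S_y\Sigma$.

\begin{lem}\label{projective}
The maps $h_{xy}$ are projective. Hence there is a local coframe $\theta:T\Sigma\to\R^{d+1}$ such that the plaques of $\cD$ are the level sets of the ray $[\theta(v)]$.
\end{lem}

We call such a coframe \emph{adapted}.

\begin{proof}
Near a vector of $O\setminus\cZ$, choose a map $I$ to $\R^d$ that restricts on each plaque of $\cE$ to a submersion defining $\cD$. Let $\cS(v)$ be the Schwarzian derivative, at $I(v)$, of the local inverse of $I|_{S_{\pi v}\Sigma}$. For $d\ge2$ this means the trace-free part of the Christoffel symbols of the pulled-back flat projective connection. The function $\cS$ is smooth. Two local diffeomorphisms from $\R^d$ to projective space differ by a projective map exactly when their Schwarzians coincide \cite{OT}. So we must show that $\cS$ is constant on the plaques of $\cD$.

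Consider a short segment to which Lemma~\ref{jets} applies. Here $\cP$ consists of the pairs $(v,h_{xy}v)$ in nearby plaques. Compose $B^{-1}A|_{T_x\Sigma}$ with a smoothly varying projection onto $T_y\Sigma$. By Lemma~\ref{jets}, the resulting family of projective maps agrees with the family $h_{xy}$ to infinite order at the pair of the segment. Therefore $\cS(v)-\cS(w)$ vanishes to infinite order on $\cP$ at this pair. Differentiating along $(0,Y)$ gives $(Y\cS)(w)=0$ for all $Y\in\cD_w$. The terminal vectors $w$ of such segments are dense, so this holds everywhere.

For $\theta_x$, take a smoothly normalized linear lift of $h_{xx_0}$, with $x_0$ fixed.
\end{proof}

\begin{lem}\label{sigma}
The form $\sigma$ vanishes on every $\Theta_v$.
\end{lem}

\begin{proof}
We may assume that $F$ is Riemannian and $v\notin\cZ$. Let $\Gamma$ be the difference between the Levi-Civita connection of $\Sigma$ and the connection that makes an adapted coframe $\theta$ parallel. Let $L$ be the skew operator on $T\Sigma$ with $\langle Lw,\cdot\,\rangle=\sigma(\,\cdot\,,w)$. The ray $[\theta(\dot c)]$ is constant along the geodesics of the plaque. So the magnetic equation gives
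\[
w\wedge\Gamma(w,w)=|w|\;w\wedge Lw
\]
on an open cone in $T_x\Sigma$. Since $\dim\Sigma\ge2$, the function $|w|$ is not rational on any open set. Hence $w\wedge Lw=0$ identically. As $L$ is skew, $L=0$.
\end{proof}

\begin{lem}\label{nozero}
The set $\cZ$ is empty.
\end{lem}

\begin{proof}
In the plaque of $\cE$ through a point of $\cZ$, take a foliation box for $\cD$ in which $\zeta$ is one of the coordinates along the plaques. By Lemma~\ref{projective}, the fibres of $\pi$ in the half box $\{\zeta>0\}$ all induce the same projective structure on the space of plaques. After shrinking the box, we may therefore choose the transverse coordinate $I$ to be projective on these fibres.

Extend $I$ to be constant on rays. Over the half box, each component of $I$ is fractional linear along straight lines in $T_x\Sigma$. So it satisfies $2I'I'''=3(I'')^2$ along such lines. By continuity, this identity also holds at points of $\cZ$.

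The form $\omega$ identifies $\cE/\cD$ with $D^*$. The projection $\cV\to\cE/\cD$ then sends $J$ to the functional $Y\mapsto\zeta\langle J'(0),Y'(0)\rangle$. So $dI|_{\cV}$ is $\zeta$ times a smooth invertible map. On $\cZ$ we get $I'=0$, and hence $I''=0$, along every line. Thus the fibre Hessian of $I$ vanishes on $\cZ$, which forces $d\zeta(\cV)=0$ there.

So along $\cZ$ the distribution $\cV$ is tangent both to $\cZ$ and to $\cD$. By dimension, each plaque of $\cD$ meets $\cZ$ in an open piece of a fibre $S_x\Sigma$.

If $\cZ$ is nonempty, some recurrent orbit crosses it twice. The local return map between the two crossings preserves the leaves of $\cD$. It therefore takes a piece of one fibre to a piece of a fibre. Since $d\ge1$, this contradicts (C2).
\end{proof}

\section{Closing geodesics within the leaves}

When $d\ge1$, Lemma~\ref{nozero} lets us normalize $f>0$ and $f(0)=1$. The field in $E\cap V_0$ with initial derivative $e\in H$ is
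\begin{equation}\label{tau}
J=f\tau e,\qquad \tau(t)=\int_0^tf(s)^{-2}\,ds .
\end{equation}

\begin{lem}\label{return}
Let $v_0\in O$ and $d\ge1$. If $q=(v,\phi_\ell v)\to(v_0,v_0)$, then $f(\ell)\to1$.
\end{lem}

\begin{proof}
By \eqref{tangent} and isotropy, $\omega(J_0,Y)=\omega(J_1,d\phi_\ell Y)$ for $(J_0,J_1)\in\cL_q$ and $Y\in D_v$. The spaces $\cL_q$ converge to a space containing the diagonal. So $d\phi_\ell|_D$ converges to the identity, and $f(\ell)=|Y(\ell)|/|Y(0)|\to1$.
\end{proof}

\begin{prop}\label{rank}
We have $d=n-1$ on all of $O$, and $\sigma=0$.
\end{prop}

\begin{proof}
Let $v_0\in O$ be recurrent, and put $x=\pi v_0$. We allow $d=0$, in which case we set $\Theta_v=\R v$ and $\cV=0$. Choose a small hypersurface $M_0$ through $x$, transverse to $v_0$. Choose a map $p:M_0\to\R^d$ with $p(x)=0$ whose differential is an isomorphism on $\Theta_{v_0}\cap T_xM_0$.

Near $(v_0,v_0)$, the pairs $(v,w)\in\cN$ with $\pi v=x$ and $\pi w\in M_0$ form a manifold. Since $\pi_*$ maps $\cD$ isomorphically onto $\Theta$, the vector $v\in S_xM$ and the displacement $r=p(\pi w)$ are coordinates on it. This manifold contains the pairs $(v,v)$. Hence
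\begin{equation}\label{closed}
r=0\quad\Longrightarrow\quad w=v .
\end{equation}

Fix a small $\varepsilon\in(0,1)$. A \emph{return} is a segment $(v,\ell)$ with $\ell>1$ whose pair lies in this manifold and satisfies $\operatorname{dist}(v,v_0)<\varepsilon$ and $|r|<\varepsilon$. Since $\cN$ contains all nearby points of $\cR$, the returns form an $(n-1)$-manifold on which $v$ is a local coordinate.

Vary a return with $\delta v\in\cV_v$. The endpoint moves in $\Theta_w\cap TM_0$, and its normal displacement is given by \eqref{tau}. The factor $f(\ell)\tau(\ell)\ge f(\ell)\tau(1)$ is bounded away from zero, by Lemma~\ref{return}. So $\delta v\mapsto\delta r$ is an isomorphism $\cV_v\to\R^d$ with uniformly bounded inverse.

The variation field $W$ is tangent to $\Theta$ along the whole segment. By Lemma~\ref{sigma}, the term $\int\sigma(W,\dot c)\,dt$ in the first variation of length vanishes, and only the endpoint term remains. Thus
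\begin{equation}\label{bound}
|\delta v|+|\delta\ell|\le C|\delta r| ,
\end{equation}
with a constant $C\ge1$ independent of the return.

By recurrence, there is a return $(v_0,\ell_0)$ with $\ell_0>2$ and $C|r_0|<\varepsilon/2$. Move it along the vector field defined by $\delta v\in\cV$ and $\delta r=-r_0$. By \eqref{bound}, it stays in a compact set of returns up to time one. At that time $r=0$.

The map $r$ is a submersion, so its zero set is a nonempty manifold of dimension $n-1-d$. By \eqref{closed}, it consists of closed geodesics through $x$. Condition (C2) now gives $d=n-1$.

Recurrent vectors are dense, so $d=n-1$ on $O$. Then $\Theta_v=T_{\pi v}M$, and Lemma~\ref{sigma} shows that $\sigma$ vanishes on a dense set.
\end{proof}

\section{Secure manifolds are flat}

We now know that $\sigma=0$ and that the submanifolds $\Sigma$ are open in $M$. We straighten the geodesics first locally and then globally.

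\begin{lem}\label{straight}
For a dense set of $w\in SM$, there is a chart near $\pi w$ in which the geodesics with velocities near $w$ are straight.
\end{lem}

\begin{proof}
Take a regular segment, with terminal vector $w$, and let $z=z_1$. Choose adapted coframes $\theta_0,\theta_1,\theta_2$ at its initial vector, its terminal vector, and its velocity at $z$. Put $I_j=[\theta_j(\cdot)]$. Apply Lemma~\ref{projective} successively along the segment. After constant linear changes of the coframes, $I_0,I_1,I_2$ then take equal values along every nearby geodesic. So $\cP=\{(v',w'):I_0(v')=I_1(w')\}$.

In a chart on the space of rays, the function $I_2(m(v',w'))-I_0(v')$ vanishes at the pairs of nearby segments. Its derivatives along the fields $(0,Y)$ are null, by \eqref{dm} and density. By $(*)$, it vanishes to infinite order on $\cP$ at those pairs. So does $\Psi$, by Lemma~\ref{jets}.

Projective maps with the same infinite jet at a point coincide. Hence, for all $(x,y)$ near the ends, $\theta_2A$ is proportional to $\theta_0$, and $\theta_2B$ is proportional to $\theta_1$. In other words,
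\[
z^*\theta_2=g_0\theta_0+g_1\theta_1
\]
with nowhere zero smooth functions $g_i(x,y)$. Differentiate, and evaluate on $X\in T_xM$ and $X'\in T_yM$:
\[
d\theta_2(AX,BX')=(X\log|g_1|)\,\theta_2(BX')-(X'\log|g_0|)\,\theta_2(AX).
\]

Fix $x$, and define $\rho$ by $\rho(z(x,y))=\log|g_0(x,y)|$. Then $X'\log|g_0|=d\rho(BX')$. Choosing $BX'=AX$ shows that $X\log|g_1|=d\rho(AX)$. So $d\theta_2=d\rho\wedge\theta_2$, and $e^{-\rho}\theta_2$ is closed.

Its pullback by $z(x,\cdot)$ is a closed coframe proportional to $\theta_1$, hence the differential of a chart. In this chart the geodesics near $w$ have constant direction.
\end{proof}

\begin{prop}\label{global}
Up to parameterization, the geodesics of $F$ are those of a flat Riemannian metric on $M$.
\end{prop}

\begin{proof}
We use two classical criteria; see \cite{Do} and \cite[Chapter 13]{Sh}. The geodesics of a spray are, up to parameterization, those of a torsion-free connection if and only if its Douglas tensor vanishes. The geodesics of such a connection are straight in suitable local charts if and only if its projective Weyl tensor (for $n\ge3$) or its Liouville tensor (for $n=2$) vanishes. These tensors are local invariants of the unparameterized geodesics.

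By Lemma~\ref{straight}, the Douglas tensor vanishes on a dense set, hence everywhere. For a connection, straightness in a given chart is a polynomial condition on the velocity. So in the charts of that lemma all geodesics are straight, and the second tensor also vanishes identically. Thus there is a developing map from the universal cover $\widetilde M$ to $S^n$. It is a local diffeomorphism taking geodesics into great circles.

No segment develops onto half a great circle. Otherwise the nearby half circles with the same ends would lift to segments violating (C2). By the Hopf--Rinow theorem, any two points of $\widetilde M$ are joined by a geodesic. So the developing map is injective, and the cone over its image is an open convex cone $\mathcal C\subset\R^{n+1}\setminus\{0\}$.

Let $v\in O$ be recurrent. By Lemma~\ref{return}, $f$ is bounded on infinitely many disjoint unit intervals in each time direction. So the function $\tau$ in \eqref{tau} maps $\R$ onto $\R$.

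Jacobi fields, taken modulo the velocity, depend only on the unparameterized geodesics. In terms of spherical arclength $s$, they are the fields $e_1\cos s+e_2\sin s$. Let $Y\in D$ be nonzero. The Jacobi field $\tau Y$ has a zero, so it is a multiple of a fixed vector. Hence $Y=\sin(s-s_0)e$ for some $s_0$ and $e$, and $\tau$ is an affine function of $\cot(s-s_0)$. Therefore $c_v$ develops onto a full open half circle, and $D_v$ consists of the variations fixing its ends.

It follows that the proper subspace $\overline{\mathcal C}\cap(-\overline{\mathcal C})$ meets the plane of this circle nontrivially. Such planes are dense in an open subset of the Grassmannian, so this subspace is a hyperplane. Thus $\mathcal C$ is a half-space.

We may now identify $\widetilde M$ with $\R^n$, so that geodesics are straight lines and the deck transformations are affine. For recurrent $v\in O$, the space $D_v$ consists of the infinitesimal translations. By continuity this holds on all of $O$. So the plaques of $\cD$ are families of parallel lines.

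Choose a small product of disjoint balls in a good set, and lift the two balls to $\R^n$. For a deck transformation $\gamma$ with linear part $L_\gamma$, consider the segment from $x$ to $\gamma y$. Lemma~\ref{jets} applies to it for an open dense set of $(x,y)$. By Baire's theorem, one pair $(x,y)$ works for all $\gamma$.

For this segment, $\cP$ is given by the condition that $v$ be proportional to $L_\gamma w$. Hence $L_\gamma$ is proportional to the value of $A^{-1}B$ at $(x,y)$, for one of finitely many screens. So the deck transformations with scalar linear part form a subgroup of finite index. The action is free, so they are translations. Therefore the linear parts form a finite group, which preserves a Euclidean metric.
\end{proof}

\begin{thm}\label{final}
Let $F$ be a Finsler metric and $\sigma$ a closed two-form on $M$. Suppose that $\sigma=0$ or that $F$ is Riemannian. The following are equivalent:
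\begin{itemize}
\item[(a)] every pair of points is secure;
\item[(b)] conditions {\rm(C1)} and {\rm(C2)} hold;
\item[(c)] $\sigma=0$ and $F=F_0+du$, with $F_0$ flat and $u\in C^\infty(M)$.
\end{itemize}
If these hold and $F$ is reversible, then $F$ is flat.
\end{thm}

\begin{proof}
Lemma~\ref{finite} shows that (a) implies (b). Under (c), the geodesics are those of a flat Riemannian metric, so (a) holds by \cite{GS}.

Assume (b). By Propositions~\ref{rank} and~\ref{global}, $\sigma=0$, and $M$ has a finite normal cover by a flat torus on which the geodesics of $F$ are straight. The remaining step is due to \cite{AB}; for smooth metrics it has the following short proof. The Euler--Lagrange equations read $v^jF_{x^jv^i}=F_{x^i}$. Differentiating in $v^k$ gives
\[
v^jF_{x^jv^iv^k}=F_{x^iv^k}-F_{x^kv^i}.
\]
The left side is symmetric in $i,k$ and the right side is skew, so both vanish.

Thus the fibre Hessian of $F$ at $(x,v)$ is constant along the line through $x$ in the direction $v$. For a dense set of $v$ this line is dense in the torus. So the Hessian does not depend on $x$.

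Let $F_0$ be the average of $F$ over all translations. Then $F-F_0$ has zero fibre Hessian, so it is a one-form. This form is closed by the vanishing of the right side above. It has mean zero, so it is exact. Both $F_0$ and the form descend to $M$, and averaging a primitive over the finite deck group gives $u$. This proves (c).

If $F$ is reversible, then so is its average $F_0$, and hence $du=0$.
\end{proof}

Theorems~\ref{finsler} and~\ref{magnetic} are the two cases of Theorem~\ref{final}. Without conjugate points, the segments with given ends are isolated, so (C2) holds automatically. This proves Corollary~\ref{cor}.

\begin{rem}
We do not treat a non-Riemannian metric $F$ together with a nonzero field $\sigma$. What is missing in that case is Lemma~\ref{sigma}, which provides the bound on $\delta\ell$ in \eqref{bound} and the vanishing of $\sigma$.
\end{rem}

\end{document}
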